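\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Adele groups and the Kunze--Stein inequality]
{Semisimple adele groups are Kunze--Stein up to a critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A unimodular locally compact group $G$ is \emph{$p$-Kunze--Stein} if $L^p(G)*L^2(G)\subseteq L^2(G)$. Semisimple groups over local fields of characteristic zero have this property for all $p<2$. For their adelic counterparts, Gorodnik and Nevo obtained an inequality for radial functions. We prove the inequality for all functions and find its exact range: the adele group of a connected semisimple group over a number field is $p$-Kunze--Stein if and only if $p<(2\kappa+2)/(\kappa+2)$, where $\kappa$ is an explicit invariant of the root datum. For $SL_n$, the condition is $p<2-1/n$. We also determine all inclusions $L^p*L^s\subseteq L^s$ on these groups. The main step is to show that the best Kunze--Stein constant of an unramified group with large residue field is exactly the $L^{p'}$-norm of its Harish-Chandra function. Finally, we show that every number in $(1,2)$ is the critical exponent of some unimodular group, and that this exponent may or may not be attained.
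\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a unimodular locally compact group and $1\leq p\leq\infty$. We call $G$ \emph{$p$-Kunze--Stein} if there is a constant $C$ such that
\begin{equation}\label{Eq:KS}
\|f*h\|_2\leq C\|f\|_p\|h\|_2\qquad(f\in L^p(G),\ h\in L^2(G)).
\end{equation}
The set $\KS(G)$ of these exponents is an interval containing $1$. It contains $2$ only when $G$ is compact (see \cite{Rickert}), and it reduces to $\{1\}$ when $G$ is amenable and noncompact. Kunze and Stein discovered in 1960 that $\KS(SL_2(\R))=[1,2)$ (see \cite{KS}). Their result was later extended as follows.

\begin{thm}[Cowling \cite{Cow1}, Veca \cite{Veca}]\label{T:CV}
If $\bG$ is a connected semisimple algebraic group over a local field $k$ of characteristic zero, then $\bG(k)$ is $p$-Kunze--Stein for every $p<2$.
\end{thm}

\noindent Cowling treats connected Lie groups with finite centre and Veca treats simply connected groups over non-archimedean fields. The stated form follows from the permanence properties in \cite[Lemma 7.1]{Cow1}. Nebbia proved the same result for closed groups of tree automorphisms that are transitive on the boundary (see \cite{Nebbia}). In every noncompact example that we know of in the literature, $\KS(G)$ is either $\{1\}$ or $[1,2)$. This raises the question of whether \eqref{Eq:KS} for one $p>1$ forces it for all $p<2$.

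The natural test case is the group $\bG(\A)$ of adelic points of a semisimple group over a number field. Gorodnik and Nevo needed a convolution inequality on this group in order to count rational points. They observed that $\KS(\bG(\A))$ is not all of $[1,2)$, and they proved a substitute for \emph{radial} functions, i.e.\ those which are bi-invariant under a good maximal compact subgroup.

\begin{thm}[Gorodnik--Nevo {\cite[Section 6]{GN}}]
If $\bG$ is semisimple and simply connected, then \eqref{Eq:KS} holds on $\bG(\A)$ for radial $f$ and $p<4/3$.
\end{thm}

\noindent As far as we know, it has remained open whether \eqref{Eq:KS} holds on $\bG(\A)$ for general $f$ and even one $p>1$. We settle this problem and compute the critical exponent.

\begin{defn}
Let $\bG$ be a nontrivial connected semisimple group. Over an algebraic closure, fix a maximal torus and a set of positive roots, and let $2\rho$ be the sum of these roots. We set
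$$\kappa=\kappa(\bG):=\min\{\la2\rho,\nu\ra:\nu\text{ is a nonzero dominant cocharacter}\}.$$
\end{defn}

\begin{thm}\label{T:IntroMain}
Let $\bG$ be a nontrivial connected semisimple group over a number field with adele ring $\A$. Then $\bG(\A)$ is $p$-Kunze--Stein if and only if
$$p<\frac{2\kappa+2}{\kappa+2}.$$
\end{thm}

\noindent This is part of Theorem \ref{T:main}, which lists all pairs $(p,s)$ with $L^p*L^s\subseteq L^s$ on $\bG(\A)$ and so computes the indicator diagram of this group in the sense of Lipsman \cite{Lipsman}. In particular, the question raised after Theorem \ref{T:CV} has a negative answer.

The best constant in \eqref{Eq:KS} for $\bG(\A)$ is the product of the best local constants. Even a uniform bound for the latter is therefore not enough, since they must converge to $1$ at a summable rate. We compute almost all of them exactly. Throughout, $p'$ denotes the conjugate of $p$.

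\begin{thm}\label{T:IntroLocal}
Fix $1<p<2$ and a semisimple root datum. There is $q_0$ with the following property. Let $G$ be an unramified group with this absolute root datum over a local field whose residue field has at least $q_0$ elements, and give the hyperspecial subgroups measure $1$. Then the best constant in \eqref{Eq:KS} is $\|\Xi\|_{p'}$, where $\Xi$ is the Harish-Chandra function of $G$.
\end{thm}

The proof runs as follows. After collecting background in Section \ref{S:prelim}, we place each positive coefficient of the boundary representation in a bounded holomorphic family and play the three lines theorem against the Plancherel formula (Section \ref{S:interp}). This part is modelled on Cowling's use of mixed-norm spaces along a chain of parabolic subgroups in \cite{Cow1}. The additional observation is that the family lives on a tube of fixed width, while the unramified unitary characters are exhausted by parameters of size $1/\log q$, where $q$ is the order of the residue field. This yields an estimate whose constant tends to $1$ as $q\to\infty$ (Proposition \ref{P:almost one}). In Section \ref{S:best}, we deduce that any pair of vectors competing with the spherical pair is almost fixed by a hyperspecial subgroup, and we rule out such pairs by a second order expansion. The passage from a near extremizer to a compact open subgroup is in the spirit of Fournier \cite{Fournier}, and the combination of concentration with a local expansion is familiar from Bianchi and Egnell \cite{BE}.

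Section \ref{S:adeles} contains the proof of the main theorem and an application to ergodic averages over arbitrary sets. It ends by determining which intervals occur as $\KS(G)$.

\section{Convolution constants and unramified groups}\label{S:prelim}

\subsection{Convolution constants}
All groups below are second countable, and $|E|$ denotes the Haar measure of a set $E$.

\begin{defn}
For a unimodular group $G$ with a fixed Haar measure and $1\leq p,s\leq\infty$, we set
$$N_G(p,s):=\sup\{\|f*h\|_s: f,h\geq0,\ \|f\|_p\leq1,\ \|h\|_s\leq1\}\in(0,\infty].$$
We write $L^p(G)*L^s(G)\subseteq L^s(G)$ to mean that $N_G(p,s)<\infty$.
\end{defn}

\noindent By duality, $N_G(p,s)=N_G(p,s')$.

\begin{lem}\label{L:product}
Let $G$ be the restricted product of countably many unimodular groups $G_v$ with respect to compact open subgroups $K_v$ of measure $1$, given for all but finitely many $v$. Then $N_G(p,s)=\prod_vN_{G_v}(p,s)$.
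\end{lem}

\begin{proof}
Consider first $f,h\geq0$ on $G_1\times G_2$, and put $\tilde f(x)=\|f(x,\cdot)\|_p$ and $\tilde h(x)=\|h(x,\cdot)\|_s$. Minkowski's inequality gives
$$\|(f*h)(x,\cdot)\|_s\leq N_{G_2}(p,s)\,(\tilde f*\tilde h)(x).$$
Hence $N_{G_1\times G_2}\leq N_{G_1}N_{G_2}$, and product functions give equality. Next, $N_{G_v}\geq N_{K_v}=1$. The group $G$ is the directed union of the open subgroups $\prod_{v\in S}G_v\times\prod_{v\notin S}K_v$ with $S$ finite, so the result follows by monotone convergence.
\end{proof}

\subsection{Unramified groups}
We refer to \cite{Tits} and \cite{Mac} for the structure theory used here. Let $k$ be a non-archimedean local field with uniformizer $\varpi$ and residue field of order $q$. Let $\bG$ be a nontrivial connected semisimple $k$-group which is \emph{unramified}, i.e.\ quasi-split and split over an unramified extension. By the \emph{type} of $\bG$ we mean its based root datum together with the action of Frobenius. A given root datum underlies only finitely many types.

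Until Section \ref{S:adeles}, the type is fixed. \emph{The positive constants $c$, $C$ and $A$ may change from line to line. They depend only on the type and on the parameters shown as subscripts, and never on $k$ or $q$.}

Let $G=\bG(k)$. Fix a maximal split torus, with cocharacter lattice $\Lambda$ of rank $l$ and Weyl group $W$. Let $P$ be the group of $k$-points of a Borel subgroup containing this torus, and let $K$ be the stabilizer of a hyperspecial point $x_0$ in its apartment. We normalize $|K|=1$. Then $G=KP$, and $G$ is the disjoint union of the sets $K\nu(\varpi)K$ with $\nu\in\Lambda$ dominant. Moreover,
\begin{equation}\label{Eq:volume}
q^{\la2\rho,\nu\ra}\leq|K\nu(\varpi)K|\leq Cq^{\la2\rho,\nu\ra}
\end{equation}
(see \cite[(3.2.15)]{Mac}). The hyperspecial subgroups of $G$ are conjugate under the $k$-points of the adjoint group (see \cite[2.5]{Tits}), which act on $G$ by measure preserving automorphisms.

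\begin{lem}\label{L:hyperspecial}
If $q$ is sufficiently large, then every compact open subgroup $H$ of $G$ with $|H|>1/2$ is hyperspecial.
\end{lem}

\begin{proof}
The group $H$ lies in the stabilizer $G_x$ of a point $x$ of the Bruhat--Tits building. Let $n_x$ be the number of chambers whose closure contains $x$. This is the number of rational Borel subgroups of the reductive quotient at $x$. The absolute root system of that quotient is a subsystem of the one of $\bG$, and the two are equal exactly when $x$ is hyperspecial (see \cite[3.5 and 3.8]{Tits}). If $\bG$ has $d$ positive absolute roots, the Bruhat decomposition therefore gives $n_{x_0}\geq q^d$, and $n_x\leq Cq^{d-1}$ unless $x$ is hyperspecial.

The stabilizer in $K$ of a chamber with vertex $x_0$ has measure $1/n_{x_0}$. Its index in the full stabilizer of that chamber is at most the number of vertices of the chamber. Since $G$ is transitive on chambers, we get $|G_x|\leq Cn_x/n_{x_0}$. So $x$ must be hyperspecial when $q$ is large. Then $|G_x|=1$ and $H$ has index less than $2$ in $G_x$.
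\end{proof}

\subsection{The boundary representation and the Plancherel measure}
Let $\sigma$ be the $K$-invariant probability measure on $X=G/P$, and put $R(g,\cdot)=d(g_*\sigma)/d\sigma$. For $1\leq s<\infty$, the formula
$$(\pi_s(g)\xi)(x)=R(g,x)^{1/s}\xi(g^{-1}x)$$
defines an isometric representation on $L^s(X,\sigma)$. We write $\pi=\pi_2$. The \emph{Harish-Chandra function} is $\Xi(g)=\la\pi(g)1,1\ra$. Let $\lambda_s$ be the left regular representation on $L^s(G)$. As $P$ is amenable, Herz's majorization principle (see \cite{Herz} and \cite{Cow2}) states that
\begin{equation}\label{Eq:Herz}
\|\lambda_s(f)\|=\|\pi_s(f)\|\qquad(0\leq f\in L^1(G)).
\end{equation}

\begin{defn}
A \emph{positive coefficient} of $G$ is a function $\varphi(g)=\la\pi(g)\xi,\eta\ra$, where $\xi,\eta\in L^2(X,\sigma)$ are strictly positive, locally constant unit vectors.
\end{defn}

\noindent Such vectors are dense among the nonnegative unit vectors. So \eqref{Eq:Herz} and duality give, for $2<r<\infty$,
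\begin{equation}\label{Eq:coefficients}
N_G(r',2)=\sup_{\|\xi\|=\|\eta\|=1}\|\la\pi(\cdot)\xi,\eta\ra\|_r=\sup_\varphi\|\varphi\|_r,
\end{equation}
where $\varphi$ runs over the positive coefficients.

The unitary characters of $P$ which are trivial on compact subgroups are identified with the torus $\widehat\Lambda$ by evaluation at the elements $\nu(\varpi)$. Let $I_\chi$ be the representation of $G$ unitarily induced from $\chi\in\widehat\Lambda$. It is irreducible for almost every $\chi$. Keeping only the spherical part of the Plancherel formula gives the following statement (see \cite[Theorem 5.1.2]{Mac}, and \cite{Cas}, \cite{Wal} for general reductive groups).

\begin{thm}[Macdonald, Harish-Chandra]\label{T:Plancherel}
There is a probability measure $\mu$ on $\widehat\Lambda$ such that
$$\int_{\widehat\Lambda}\|I_\chi(f)\|_{\rm HS}^2\,d\mu(\chi)\leq\|f\|_2^2\qquad(f\in L^1(G)\cap L^2(G)).$$
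Its density with respect to normalized Haar measure has the form
$$\frac{Q}{\#W}\prod_{j=1}^n\frac{|1-\chi(\nu_j)^2|^2}{|1-a_j\chi(\nu_j)|^2\,|1+b_j\chi(\nu_j)|^2},$$
where $Q\geq1$, $0<a_j,b_j\leq1$, and $\nu_1,\dots,\nu_n\in\Lambda\setminus\{0\}$ depend only on the type.
\end{thm}

We need the density only through the next lemma.

\begin{lem}\label{L:balls}
Let $\mathbf e:\R^l\to\widehat\Lambda$ be a covering homomorphism depending only on the type. Then $\mu(\mathbf e(B))\geq c\min(1,\varrho)^A$ for every ball $B\subseteq\R^l$ of radius $\varrho$.
\end{lem}

\begin{proof}
We may assume that $\varrho\leq1$ and that $\mathbf e$ is injective on balls of radius $\varrho$. Write $\mathbf e(t)(\nu_j)^2=\exp(iL_j(t))$, where $L_j$ is a nonzero linear form. The proportion of $B$ on which $|1-\exp(iL_j)|<\ep\varrho$ is at most $C\ep$. Taking $\ep$ small, we see that the density of $\mu$ is at least $c\varrho^{2n}$ on half of $\mathbf e(B)$. The lemma follows with $A=l+2n$.
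\end{proof}

\section{Interpolation of positive coefficients}\label{S:interp}

We first construct the holomorphic family on which our estimates rest. Put
$$\mathcal T=\{z\in\C^l:|\re z_j|\leq1/2\text{ for all }j\}.$$

\begin{prop}\label{P:family}
There is a covering homomorphism $\mathbf e:\R^l\to\widehat\Lambda$, depending only on the type, with the following property. Every positive coefficient $\varphi$ belongs to a family $\varphi_z(g)$, continuous on $\C^l\times G$ and holomorphic in $z$, such that\\
$(i)$ $\varphi_0=\varphi$;\\
$(ii)$ $|\varphi_z(g)|\leq1$ for $z\in\mathcal T$ and $g\in G$;\\
$(iii)$ for $t\in\R^l$, the function $\varphi_{it}$ is a matrix coefficient of $I_{\mathbf e(t\log q)}$ associated with two unit vectors.
\end{prop}

\begin{proof}
Number the simple relative roots, and let $P_j\supseteq P$ be the parabolic subgroup whose Levi factor has the first $j$ of them as its simple roots. Thus $P=P_0\subset P_1\subset\dots\subset P_l=G$. For a measure on $X$, a subscript $j$ will denote its image on $G/P_j$. Functions on $G/P_j$ are viewed as functions on $X$, and $\mathcal F_j$ is the $\sigma$-algebra they generate.

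Write $\varphi=\la\pi(\cdot)\xi,\eta\ra$ and consider the probability measures $\alpha=\xi^2\sigma$ and $\beta=\eta^2\sigma$. For $g\in G$, set
$$D_j=\frac{d(g_*\alpha_j)}{d\beta_j}\quad(0\leq j\leq l),\qquad Y_j=\frac{D_{j-1}}{D_j}\quad(1\leq j\leq l).$$
These are strictly positive and locally constant on $G\times X$, and $D_l=1$. Define
$$\varphi_z(g)=\int_X\prod_{j=1}^lY_j^{1/2+z_j}\,d\beta.$$
Then $\varphi_0(g)=\int D_0^{1/2}d\beta=\varphi(g)$, which is $(i)$.

With respect to $\beta$, we have $\mathbb E[D_{j-1}\mid\mathcal F_j]=D_j$ and so $\mathbb E[Y_j\mid\mathcal F_j]=1$. Jensen's inequality gives $\mathbb E[Y_j^\theta\mid\mathcal F_j]\leq1$ for $0\leq\theta\leq1$. Since $Y_{j+1},\dots,Y_l$ are $\mathcal F_j$-measurable, conditioning on $\mathcal F_1,\dots,\mathcal F_l$ in turn proves $(ii)$.

For $(iii)$, put $t_0=0$ and $u_j=t_{j+1}-t_j$. All products below are over $0\leq j<l$. We have $\varphi_{it}(g)=\int D_0^{1/2}\prod D_j^{iu_j}d\beta$. Let
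$$R_j(g,\cdot)=\frac{d(g_*\sigma_j)}{d\sigma_j},\qquad\xi_t=\xi\prod\Big(\frac{d\alpha_j}{d\sigma_j}\Big)^{iu_j},\qquad\eta_t=\eta\prod\Big(\frac{d\beta_j}{d\sigma_j}\Big)^{iu_j}.$$
Then $\xi_t$ and $\eta_t$ are unit vectors, and the chain rule gives
$$\varphi_{it}(g)=\int_XR(g,x)^{1/2}\Big(\prod R_j(g,x)^{iu_j}\Big)\xi_t(g^{-1}x)\overline{\eta_t(x)}\,d\sigma(x).$$
This is a coefficient of $\pi$ twisted by the cocycle $\prod R_j^{iu_j}$. The twisted representation is the one induced from the character $b\mapsto\prod R_j(b,o)^{iu_j}$ of $P$, where $o\in X$ is the base point. Each $R_j(\cdot,o)$ is a positive character of $P$, hence trivial on compact subgroups, and
$$R_j(\nu(\varpi),o)=q^{-\la2\rho_j,\nu\ra},$$
where $2\rho_j$ is the sum of the roots in the unipotent radical of $P_j$. So the inducing character is $\mathbf e(t\log q)$, where
$$\mathbf e(t)(\nu):=\exp\Big(-i\sum_{j=0}^{l-1}(t_{j+1}-t_j)\la2\rho_j,\nu\ra\Big).$$
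Finally, $\rho_j$ vanishes on the first $j$ simple relative coroots and is positive on the others. Hence $\rho_0,\dots,\rho_{l-1}$ are linearly independent on $\Lambda\otimes\R$, and $\mathbf e$ is a covering.
\end{proof}

Given a positive coefficient $\varphi$ and $f\in L^1(G)\cap L^2(G)$, put
$$F(z)=\int_Gf(g)\varphi_z(g)\,dg\qquad(z\in\mathcal T).$$
This function is continuous, holomorphic in the interior of $\mathcal T$, and bounded by $\|f\|_1$. Moreover, $|F(it)|\leq\|I_{\mathbf e(t\log q)}(f)\|$. So Theorem \ref{T:Plancherel} shows that, for every ball $B\subseteq\R^l$,
\begin{equation}\label{Eq:key}
\mu\big(\mathbf e((\log q)B)\big)\,\inf_{t\in B}|F(it)|^2\leq\|f\|_2^2.
\end{equation}
We apply \eqref{Eq:key} twice. The first application controls the small values of $\varphi$, uniformly in $q$.

\begin{prop}\label{P:level}
Every positive coefficient $\varphi$ satisfies
$$|\{\varphi>u\}|\leq Cu^{-2}\big(\log(e/u)\big)^A\qquad(0<u<1).$$
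In particular, $N_G(r',2)\leq C_r$ for every $2<r<\infty$.
\end{prop}

\begin{proof}
Let $E\subseteq\{\varphi>u\}$ be compact and of positive measure, and take $f=1_E/|E|$. Put $M=\sup_{t\in\R^l}|F(it)|$ and $L=\log(e/M)$. Then $u<F(0)\leq M\leq1$ and $L\geq1$.

Suppose that all coordinates of $z$ except $z_j$ are imaginary and that $|\re z_j|\leq1/(2L)$. The three lines theorem gives
$$|F(z)|\leq M^{1-2|\re z_j|}\leq eM.$$
By Cauchy's estimate, $|\partial_jF(it)|\leq2eLM$ for all $t$ and $j$. Hence $|F(it)|\geq M/2$ on some ball of radius $c/L$. Since $\log q\geq\log2$, Lemma \ref{L:balls} and \eqref{Eq:key} give $cL^{-A}M^2\leq1/|E|$. As $M>u$, this proves the first assertion. The second follows from \eqref{Eq:coefficients} and the formula $\|\varphi\|_r^r=\int_0^1ru^{r-1}|\{\varphi>u\}|\,du$.
\end{proof}

\begin{cor}\label{C:Xi}
If $2<r<\infty$ and $0<\gamma<r/2-1$, then
$$\|\Xi\|_r^r-1=\int_{G\setminus K}\Xi^r\leq C_{r,\gamma}\,q^{-\gamma\kappa}.$$
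\end{cor}

\begin{proof}
The function $\Xi$ is a positive coefficient which is constant on the double cosets of $K$ and equal to $1$ on $K$. As $r/(1+\gamma)>2$, Proposition \ref{P:level} gives $|KgK|\leq C_{r,\gamma}\Xi(g)^{-r/(1+\gamma)}$. Thus
$$|KgK|\,\Xi(g)^r\leq C_{r,\gamma}|KgK|^{-\gamma}.$$
Every nonzero dominant $\nu\in\Lambda$ satisfies $\la2\rho,\nu\ra\geq\kappa$. By \eqref{Eq:volume}, the integral is therefore at most
$$C_{r,\gamma}\,q^{-\gamma\kappa}\sum_\nu2^{-\gamma(\la2\rho,\nu\ra-\kappa)},$$
where the sum is over these $\nu$. This series converges and does not involve $q$.
\end{proof}

The second application of \eqref{Eq:key} uses that $\mu$ has total mass exactly $1$.

\begin{prop}\label{P:almost one}
Every positive coefficient $\varphi$ satisfies
$$\int_{\{\varphi>u\}}\varphi^2\leq1+\frac{C_u}{\log q}\qquad(0<u<1).$$
\end{prop}

\begin{proof}
Choose a ball $B_0$ centred at $0$ with $\mathbf e(B_0)=\widehat\Lambda$, and let $B=(\log q)^{-1}B_0$. For $f\in L^1(G)\cap L^2(G)$, we get $\inf_{t\in B}|F(it)|\leq\|f\|_2$ from \eqref{Eq:key}. Cauchy's estimate gives $|\partial_jF(it)|\leq2\|f\|_1$. Hence
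$$\Big|\int_Gf\varphi\Big|=|F(0)|\leq\|f\|_2+\frac{C\|f\|_1}{\log q}.$$
Take $f=\varphi1_{\{\varphi>u\}}$, for which $\|f\|_1\leq C_u$ by Proposition \ref{P:level}. We obtain $\|f\|_2^2\leq\|f\|_2+C_u/\log q$. Since $\|f\|_2\leq(1+\|f\|_2^2)/2$, the result follows.
\end{proof}

\section{The best constant for large residue fields}\label{S:best}

We fix $2<r<\infty$ in this section. If $H$ is a hyperspecial subgroup of $G$, we let $V^H$ be the space of $\pi(H)$-fixed vectors in $L^2(X,\sigma)$. Since $G=KP$, the space $V^K$ consists of the constants.

The first step is to locate the positive coefficients of norm at least $1$.

\begin{prop}\label{P:concentration}
Let $0<\ep\leq1/10$. The following holds when $q$ is sufficiently large in terms of $r$, $\ep$ and the type. If $\varphi=\la\pi(\cdot)\xi,\eta\ra$ is a positive coefficient with $\|\varphi\|_r\geq1$, then there are a hyperspecial subgroup $H$ and $g_0\in G$ such that $\xi$ and $\pi(g_0)^{-1}\eta$ both lie within distance $3\ep$ of $V^H$.
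\end{prop}

\begin{proof}
Put $\delta=\ep^2/8$, $E=\{\varphi>1-\delta\}$ and $\theta=(1-\delta)^{r-2}<1$. By Proposition \ref{P:level}, we can fix $u\in(0,1-\delta)$, independent of $q$ and $\varphi$, such that
$$\int_{\{\varphi\leq u\}}\varphi^r\leq\int_0^urv^{r-1}|\{\varphi>v\}|\,dv\leq\frac{1-\theta}{8}.$$
We have $\varphi^r\leq\theta\varphi^2$ off $E$, and $\varphi^r\leq\theta\varphi^2+1-\theta$ on $E$. So Proposition \ref{P:almost one} gives
$$1\leq\int_G\varphi^r\leq\frac{1-\theta}{8}+\theta\Big(1+\frac{C_u}{\log q}\Big)+(1-\theta)|E|.$$
Hence $|E|>3/4$ when $q$ is large.

Consider the symmetric open sets
$$U(a)=\{g\in G:\|\pi(g)\xi-\xi\|<a\},$$
which satisfy $U(a)U(b)\subseteq U(a+b)$. For $g\in E$, we have
$$\|\pi(g)\xi-\eta\|=(2-2\varphi(g))^{1/2}<\ep/2.$$
Fix $g_0\in E$. Then $g_0^{-1}E\subseteq U(\ep)$, so $|U(\ep)|>3/4$. On the other hand, the positive coefficient $\la\pi(\cdot)\xi,\xi\ra$ exceeds $1-25\ep^2/2\geq7/8$ on $U(5\ep)$. Since $(8/7)^2<3/2$, Proposition \ref{P:almost one} gives $|U(5\ep)|<3/2$ when $q$ is large.

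Let $g\in U(4\ep)$. The sets $gU(\ep)$ and $U(\ep)$ both lie in $U(5\ep)$, and their measures force them to meet. Thus $g\in U(2\ep)$. It follows that $H:=U(2\ep)$ is an open subgroup. It has finite measure, so it is compact, and it is hyperspecial by Lemma \ref{L:hyperspecial}. The average of $\pi(h)\xi$ over $h\in H$ belongs to $V^H$ and is within $2\ep$ of $\xi$. Finally, $\|\pi(g_0)^{-1}\eta-\xi\|<\ep/2$.
\end{proof}

The second step is to show that spherical vectors are local maximizers, on a neighbourhood whose size does not depend on $q$.

\begin{prop}\label{P:local}
There is $\tau_0>0$, depending only on $r$ and the type, such that the following holds for all sufficiently large $q$. If $H$ is hyperspecial and $\xi,\eta$ are unit vectors within distance $\tau_0$ of $V^H$, then
$$\|\la\pi(\cdot)\xi,\eta\ra\|_r\leq\|\Xi\|_r.$$
\end{prop}

\begin{proof}
There is a measure preserving automorphism of $G$, coming from the adjoint group, which carries $K$ to $H$. It carries $P$ to a $G$-conjugate of $P$ and so preserves the equivalence class of $\pi$. We may therefore assume that $H=K$.

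After multiplying by scalars of modulus one, write $\xi=a1+\xi'$ and $\eta=b1+\eta'$, where $a,b\geq0$ and $\xi',\eta'\perp1$. Put $\tau=\max(\|\xi'\|,\|\eta'\|)$, so that $\tau\leq\min(1,\tau_0)$. Then $\la\pi(\cdot)\xi,\eta\ra=ab\,\Xi+y$, where
$$y(g)=a\la\pi(g)1,\eta'\ra+b\la\pi(g)\xi',1\ra+\la\pi(g)\xi',\eta'\ra.$$
By \eqref{Eq:coefficients} and Proposition \ref{P:level}, $\|y\|_r\leq C_r\tau$. The averages of $\xi'$ and $\eta'$ over $K$ vanish, so $y$ has integral zero on every double coset of $K$. Since $\Xi^{r-1}y$ is integrable by H\"older's inequality,
\begin{equation}\label{Eq:first order}
\int_G\Xi^{r-1}y=0.
\end{equation}
On $K$, the first two terms of $y$ vanish and $|y|\leq\tau^2$. So H\"older's inequality on $G\setminus K$ gives
\begin{equation}\label{Eq:second order}
\int_G\Xi^{r-2}|y|^2\leq\tau^4+C_r\,\omega\tau^2,\qquad\omega:=\|\Xi1_{G\setminus K}\|_r^{r-2}.
\end{equation}

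For $x\geq0$ and $w\in\C$, Taylor's theorem gives
$$|x+w|^r\leq x^r+rx^{r-1}\re w+C_r(x^{r-2}|w|^2+|w|^r).$$
We take $x=ab\,\Xi(g)$ and $w=y(g)$, and integrate. Using \eqref{Eq:first order}, \eqref{Eq:second order}, $(ab)^r\leq(ab)^2\leq1-\tau^2$ and $\|\Xi\|_r\geq1$, we obtain
$$\|\la\pi(\cdot)\xi,\eta\ra\|_r^r\leq\|\Xi\|_r^r-\tau^2\big[1-C_r(\tau^2+\omega+\tau^{r-2})\big].$$
By Corollary \ref{C:Xi}, $\omega\to0$ as $q\to\infty$. Since $r>2$, the bracket is positive once $\tau_0$ is small and $q$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:IntroLocal}]
Put $r=p'$. As only finitely many types have the given root datum, we may fix one. Let $\ep=\min(1/10,\tau_0/3)$, and take $q$ large enough for Propositions \ref{P:concentration} and \ref{P:local}.

Let $\varphi=\la\pi(\cdot)\xi,\eta\ra$ be a positive coefficient. If $\|\varphi\|_r<1$, then $\|\varphi\|_r\leq\|\Xi\|_r$. Otherwise, take $H$ and $g_0$ from Proposition \ref{P:concentration}. Proposition \ref{P:local} applies to
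$$\la\pi(g)\xi,\pi(g_0)^{-1}\eta\ra=\varphi(g_0g),$$
and again $\|\varphi\|_r\leq\|\Xi\|_r$. Since $\Xi$ is itself a positive coefficient, \eqref{Eq:coefficients} gives $N_G(p,2)=\|\Xi\|_r$.
\end{proof}

We also need a lower bound, which is valid for every $q$.

\begin{lem}\label{L:lower}
Let $1<p\leq\infty$ and $1\leq s\leq2$. If $g\in G\setminus K$, then
$$N_G(p,s)^{p'}\geq1+|KgK|^{1-p'/s'}.$$
\end{lem}

\begin{proof}
Let $\Xi_s(h)=\int_XR(h,x)^{1/s}d\sigma(x)$. By \eqref{Eq:Herz}, $\int f\,\Xi_s\leq N_G(p,s)\|f\|_p$ for $0\leq f\in C_c(G)$. Hence $\|\Xi_s\|_{p'}\leq N_G(p,s)$.

The function $x\mapsto\int_{KgK}R(h,x)\,dh$ is $K$-invariant and has integral $|KgK|$, so it is constantly $|KgK|$. As $R(\cdot,x)$ is constant on $gK$, we get $R(g,x)\leq|KgK|$. Therefore
$$\Xi_s(g)=\int_XR(g,x)\,R(g,x)^{-1/s'}d\sigma(x)\geq|KgK|^{-1/s'}.$$
It remains to integrate the bi-$K$-invariant function $\Xi_s^{p'}$ over $K\cup KgK$.
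\end{proof}

\section{Convolution on adele groups and restricted products}\label{S:adeles}

We can now prove our main result. Its case $s=2$ is Theorem \ref{T:IntroMain}.

\begin{thm}\label{T:main}
Let $\bG$ be a nontrivial connected semisimple group over a number field $F$ with adele ring $\A$, and let $G=\bG(\A)$. The following are equivalent for $1<p\leq\infty$ and $1\leq s\leq\infty$.\\
$(i)$ $L^p(G)*L^s(G)\subseteq L^s(G)$;\\
$(ii)$ $p'>(1+1/\kappa)\max(s,s')$.
\end{thm}

\begin{proof}
The group $G$ is the restricted product of the groups $G_v=\bG(F_v)$ with respect to their subgroups $K_v$ of integral points. At all but finitely many places $v$, the group $\bG$ is unramified and $K_v$ is hyperspecial (see \cite[3.9.1]{Tits}). Only finitely many types occur at these places. Let $q_v$ be the order of the residue field at $v$. By duality, we may assume $s\leq2$.

$(ii)\Longrightarrow(i)$. First let $2+2/\kappa<r<\infty$, and choose $\gamma$ with $1/\kappa<\gamma<r/2-1$. By Theorem \ref{T:IntroLocal} and Corollary \ref{C:Xi},
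$$N_{G_v}(r',2)^r\leq1+C_{r,\gamma}\,q_v^{-\gamma\kappa}$$
for all but finitely many $v$. The remaining local constants are finite by Theorem \ref{T:CV}. Since $\gamma\kappa>1$, the series $\sum_vq_v^{-\gamma\kappa}$ converges, and Lemma \ref{L:product} gives $N_G(r',2)<\infty$.

Now assume $(ii)$. Put $\theta=2/s'\in(0,1]$ and $r=\theta p'$, so that $r>2+2/\kappa$. We have
$$\Big(\frac1p,\frac1s\Big)=\theta\Big(\frac1{r'},\frac12\Big)+(1-\theta)(1,1).$$
As $N_G(1,1)=1$, the bilinear Riesz--Thorin theorem gives $N_G(p,s)\leq N_G(r',2)^\theta<\infty$.

$(i)\Longrightarrow(ii)$. Let $S$ be the set of places as above which split completely in a fixed finite Galois extension that splits $\bG$. By Chebotarev's theorem, $\sum_{v\in S}q_v^{-1}=\infty$. For $v\in S$, the group $\bG$ is split over $F_v$, so a cocharacter realizing $\kappa$ belongs to the lattice $\Lambda$ of $G_v$. Lemma \ref{L:lower} and \eqref{Eq:volume} give
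$$N_{G_v}(p,s)^{p'}\geq1+c_{p,s}\,q_v^{\kappa(1-p'/s')}\qquad(v\in S).$$
By Lemma \ref{L:product}, $(i)$ implies $\sum_{v\in S}q_v^{\kappa(1-p'/s')}<\infty$. Hence $\kappa(p'/s'-1)>1$, which is $(ii)$.
\end{proof}

\begin{exm}
Suppose $\bG$ is absolutely almost simple and simply connected, with dual Coxeter number $h^\vee$. The minimum defining $\kappa$ is attained at the coroot of the highest root, so $\kappa=2h^\vee-2$ and
$$\KS(\bG(\A))=[1,\,2-1/h^\vee).$$
The critical exponent is thus $2-1/n$ for $SL_n$ and $59/30$ for $E_8$. It is not invariant under isogeny: for $PGL_n$ we have $\kappa=n-1$, and the critical exponent is $2n/(n+1)$.
\end{exm}

Gorodnik and Nevo combine their radial inequality with Nevo's spectral transfer principle \cite{Nevo} to obtain mean ergodic theorems for radial averages on $\bG(\A)$. The same transfer argument now applies to averages over arbitrary sets.

\begin{cor}
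Let $G=\bG(\A)$ be as in Theorem \ref{T:main}. Suppose $G$ acts by measure preserving transformations on a standard probability space, and let $T$ be its representation on the square integrable functions of mean zero. Assume that $T^{\otimes n}$ is weakly contained in $\lambda_2$ for some even $n\geq2$. Then, for $0<\theta<\kappa/(2\kappa+2)$, there is a constant $C$ such that
$$\Big\|\frac1{|B|}\int_BT(g)\,dg\Big\|\leq C|B|^{-\theta/n}$$
for every Borel set $B\subseteq G$ of finite positive measure.
\end{cor}

\begin{proof}
Let $f=1_B/|B|$ and $p'=1/\theta$. The norm of $T(f)$ can be computed on real-valued unit vectors $\xi,\eta$. For these, Jensen's inequality gives
$$\la T(f)\xi,\eta\ra^n\leq\int_Gf(g)\la T(g)\xi,\eta\ra^n\,dg\leq\|\lambda_2(f)\|\leq N_G(p,2)|B|^{-\theta}.$$
The constant $N_G(p,2)$ is finite by Theorem \ref{T:main}.
\end{proof}

We finish by determining the possible Kunze--Stein ranges of unimodular groups.

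\begin{thm}
A set is equal to $\KS(G)$ for some noncompact unimodular group $G$ if and only if it is an interval which contains $1$ and is contained in $[1,2)$.
\end{thm}

\begin{proof}
Necessity was recalled in the introduction. The intervals $\{1\}$ and $[1,2)$ are realized by $\mathbb Z$ and $SL_2(\R)$. It remains to realize $[1,p_0)$ and $[1,p_0]$ for $1<p_0<2$.

Let $(q_j)$ be a sequence of primes tending to infinity, with repetitions allowed. Let $G$ be the restricted product of the groups $G_j=PGL_2(\Q_{q_j})$ with respect to the subgroups $PGL_2(\mathbb Z_{q_j})$. The nontrivial double cosets of $PGL_2(\mathbb Z_q)$ in $PGL_2(\Q_q)$ are indexed by $n\geq1$. The $n$th has measure $(q+1)q^{n-1}$, and $\Xi$ takes the value $\big(1+n\frac{q-1}{q+1}\big)q^{-n/2}$ on it. So for $1<p<2$, Theorem \ref{T:IntroLocal} gives
$$N_{G_j}(p,2)^{p'}\leq1+C_p\,q_j^{1-p'/2}$$
for all large $j$. The remaining local constants are finite by Proposition \ref{P:level}. Lemma \ref{L:lower} gives the lower bound $1+(q_j+1)^{1-p'/2}$ for every $j$. By Lemma \ref{L:product},
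$$p\in\KS(G)\iff\sum_jq_j^{1-p'/2}<\infty.$$

Put $a=p_0'/2-1>0$. By Bertrand's postulate, we may choose $q_j$ comparable to $j^{1/a}$, which gives $\KS(G)=[1,p_0)$. Choosing $q_j$ comparable to $(j\log^2(j+1))^{1/a}$ instead gives $\KS(G)=[1,p_0]$.
\end{proof}

The groups with a critical exponent in $(1,2)$ obtained above are not compactly generated. We do not know whether a compactly generated group can have such an exponent.

\end{document}
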